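\documentclass[oneside]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\BB{\mathbf{B}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\txtd{{\textnormal{d}}}
\def\txti{{\textnormal{i}}}
\def\Id{{\textnormal{Id}}}
\def\one{\mathbf{1}}

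\begin{document}

\title[Integrable bounds and explosion for rough PDEs]{Integrable bounds and explosion for semilinear rough partial differential equations with Lipschitz diffusion coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a global Lipschitz condition prevents the explosion of a rough equation driven by a fractional Brownian motion with Hurst index $H\in(1/4,1/2)$. For $H>1/3$ we prove that semilinear rough partial differential equations with nonlinear, unbounded, Lipschitz diffusion coefficients have global solutions, whose controlled rough path norm has moments of all orders. For $H<1/3$ we exhibit a planar equation which explodes almost surely, although all derivatives of its coefficients are bounded. For finite-dimensional equations with such coefficients there is no explosion at $H=1/3$.
\end{abstract}

\maketitle

\section{Introduction}

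We consider the rough partial differential equation
\begin{align}\label{main}
\begin{cases}
\txtd y_t=[A(t)y_t+F(t,y_t)]~\txtd t+G(y_t)~\txtd\BB_t,\\
y_0\in E_\alpha,
\end{cases}
\end{align}
on a scale of Banach spaces $(E_\beta)_{\beta\in\R}$. Here $\BB$ is the canonical lift of a $d$-dimensional fractional Brownian motion $B$ with Hurst index $H\in(1/4,1/2)$. The diffusion coefficient $G$ is nonlinear, unbounded and globally Lipschitz, and it may lose spatial regularity. Sections~\ref{sec:crp} and~\ref{sec:sol} contain the exact hypotheses.

For It\^o equations a global Lipschitz condition gives global solutions with finite moments. Our goal is to decide whether this remains true for~\eqref{main}. The known moment bounds descend from the work of Cass, Litterer and Lyons~\cite{CLL13}. They cover bounded smooth coefficients~\cite{GVR25,BGS25} and, by the work of Blessing Neam\c{t}u and Ghani Varzaneh~\cite{BGV25} which motivated ours, linear coefficients. For the sum of a linear and a bounded coefficient, even global existence is a problem, and this is already so in finite dimensions. The obstacle is that $DG\,G$ need not be Lipschitz. The pathwise criteria therefore assume global Lipschitz or H\"older bounds on $DG\,G$ and its higher order analogues~\cite{Lej12,BC20,HN22,ABZ26}, or they impose sublinear growth on $G$ or decay on its higher derivatives~\cite{Dav08,LY25,Yin26}.

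We show that the answer changes at $H=1/3$. For $H>1/3$, Theorem~\ref{thm:ibound} states that the solution is almost surely global and that its controlled rough path norm satisfies
\begin{align}\label{intro:tail}
\PP\Big(\|y,G(y)\|_{\mathscr D^\gamma_{\BB,\alpha}([0,1])}>(1+|y_0|_\alpha)e^{r}\Big)\le C\exp\big(-c\,r^{1+2(H-\sigma)}\big),
\end{align}
where $\sigma<H$ is the loss of spatial regularity. The constants depend on $G$ only through its growth and Lipschitz constants, and no ellipticity is required. For $H<1/3$, Theorem~\ref{thm:explosion} states that the system
\begin{align}\label{example}
\txtd X_t=Y_t~\txtd B^1_t+\cos X_t~\txtd B^2_t,\qquad \txtd Y_t=\sin X_t~\txtd B^2_t
\end{align}
explodes almost surely from every initial point. One of its vector fields is linear and the other one belongs to $C_b^\infty$. Theorem~\ref{thm:critical} treats $H=1/3$. Altogether, \emph{the finite-dimensional equations whose vector fields are smooth with bounded derivatives are all non-explosive if and only if $H\ge1/3$.} To our knowledge neither implication was known. The positive results have no pathwise version: by Proposition~\ref{prop:det}, for each $\gamma\in(1/3,1/2)$ some weakly geometric $\gamma$-H\"older rough path makes~\eqref{example} explode.

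The paper is organized as follows. Section~\ref{sec:crp} fixes the setting and introduces our main tool. The conditional mean of a line integral along $B$ can be written as an average of ordinary line integrals along curves of finite length. It can therefore be estimated without differentiating the integrand. Splitting $B$ into its conditional mean and an independent part is a standard device, see~\cite{HL20}. Matsuda and Perkowski~\cite{MP24} and Matsuda and Mayorcas~\cite{MM23} combined it with stochastic sewing to integrate irregular functions of $B$ and to lower the regularity needed for pathwise uniqueness.

In Section~\ref{sec:sol} we use this tool to replace the term $DG\,G\,\mathbb B$ in the local expansion of the solution. The defect of additivity of the new expansion has two parts. One is a martingale difference of order $2H$, and the other is a remainder of order close to $3H$. Both are controlled by the Lipschitz constant of $G$. Treating two such parts separately is the idea of L\^e's stochastic sewing lemma~\cite{Le20}. We obtain a linear a priori bound on certain good dyadic intervals.

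In Section~\ref{sec:ibound} we count the intervals which are not good. This count plays the role of the number of greedy points in~\cite{CLL13} and yields~\eqref{intro:tail}. We apply the result to rough differential equations and to reaction-diffusion systems. Section~\ref{sec:critical} deals with $H=1/3$, where the remainders diverge logarithmically.

Section~\ref{sec:explosion} is devoted to~\eqref{example}. Heuristically, if $Y$ is of size $\rho$, then the phase $X$ decorrelates in time $\rho^{-1/H}$, and during this time $Y$ gains $\rho^{-2}$ on average. The resulting drift $\rho^{1/H-2}$ is superlinear exactly for $H<1/3$.

We point out that our positive results concern a given initial datum, as in the It\^o theory. Unlike the bound of~\cite{BGV25} for linear $G$, they do not contain a supremum over a ball of initial data inside the probability, and they use the specific structure of fractional Brownian motion.

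\section{Controlled rough paths and conditional integrals}\label{sec:crp}

\subsection{Parabolic evolution families}
We work on the time interval $[0,1]$. Other time horizons follow by scaling. We fix $\alpha\in\R$. The operators $A(t)$ enter only through their evolution family $(U_{t,s})_{0\le s\le t\le1}$.

\begin{assumption}\label{ass:U}
The spaces $(E_\beta,|\cdot|_\beta)$ are separable and decrease in $\beta$, and $U$ is a strongly continuous evolution family on them. Moreover, the following hold.
\begin{enumerate}
\item There is $C_U\ge1$ such that for $\alpha-3\le\beta\le\beta'\le\alpha$ and $s<t$ we have $|x|_\beta\le C_U|x|_{\beta'}$ and
\begin{align}\label{regularity}
\begin{split}
|U_{t,s}x|_{\beta'}&\le C_U(t-s)^{\beta-\beta'}|x|_\beta,\\
|(U_{t,s}-\Id)x|_\beta&\le C_U(t-s)^{\beta'-\beta}|x|_{\beta'}\quad\text{if }\beta'-\beta\le1.
\end{split}
\end{align}
\item Each $E_\beta$ is $2$-smooth, that is, $|x+x'|_\beta^2+|x-x'|_\beta^2\le2|x|_\beta^2+2C_\beta^2|x'|_\beta^2$ for some $C_\beta$.
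\end{enumerate}
\end{assumption}

The estimates~\eqref{regularity} are the usual ones, see~\cite{GHN21,BGV25}. The second condition holds for Hilbert spaces and for Bessel potential spaces with integrability exponent in $[2,\infty)$. For $E_\beta$-valued martingale differences $e_1,\dots,e_n$ it gives $\E|\sum e_i|_\beta^2\le C_\beta^2\sum\E|e_i|_\beta^2$. If in addition $|e_i|_\beta\le b$ for all $i$, then by~\cite[Theorem 3.5]{Pin94}
\begin{align}\label{pinelis}
\PP\Big(\Big|\sum_{i\le n}e_i\Big|_\beta>rb\sqrt n\Big)\le2\exp\big(-r^2/(2C_\beta^2)\big).
\end{align}

\subsection{Notations}
\begin{enumerate}
\item We write $a\lesssim b$ if $a\le Cb$. The constants $c,C>0$ may change from line to line.
\item For a random variable $\zeta$, the notation $\zeta=O_*(a)$ means that $\|\zeta\|_{L^q(\PP)}\le C_qa$ for every $q<\infty$.
\item An interval $I$ has endpoints $s_I<t_I$, midpoint $u_I$, left half $I'$ and right half $I''$. For a path $x$ we set $x_{s,t}=x_t-x_s$. We write $x_I$ for $x_{s_I,t_I}$, also for two-parameter functions.
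\item By $\cD_k(J)$ we denote the partition of $J$ into $2^k$ intervals of equal length. We set $\cD(J)=\bigcup_{k\ge0}\cD_k(J)$ and $\cD_k=\cD_k([0,1])$. The elements of $\cD([0,1])$ are called dyadic.
\item The norm of $E_\beta^d=L(\R^d,E_\beta)$ is also denoted by $|\cdot|_\beta$.
\end{enumerate}

\subsection{Rough path theory}
Let $W$ be a two-sided Brownian motion in $\R^d$. Let $\cF_t$ be the completed $\sigma$-field generated by its increments up to time $t$, and let $\E_t=\E[\,\cdot\,|\cF_t]$. We use the representation
\[
B_t=\int_\R\big(\cK(t-v)-\cK(-v)\big)~\txtd W_v,\qquad\cK(r)=c_Hr^{H-1/2}\one_{r>0}.
\]
Fix $p\in(\max\{3,1/H\},4)$ and write $\|\mathbf x\|_{p;I}$ for the homogeneous $p$-variation norm of a geometric rough path $\mathbf x$ on $I$. Besides the continuity of the solution map, of rough integration and of the translation $T_\psi$ by a smooth path $\psi$, we use the following finite-dimensional facts from~\cite{CQ02} and~\cite[Chapters 10 and 15]{FV10}.
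\begin{itemize}
\item[\textbf{(R1)}] The lifts of the piecewise linear interpolations of $B$ on uniform grids converge to $\BB$ in $p$-variation, in every $L^q(\PP)$ and at a polynomial rate. We have $\|\BB\|_{p;I}=O_*(|I|^H)$. For smooth $\psi$, the lift of $B+\psi$ is $T_\psi\BB$.
\item[\textbf{(R2)}] If $V\in C^4_b$ and $\txtd z=V(z)~\txtd\mathbf x$, then
\[
\Big|z_{s,t}-\sum_{l=1}^3\sum_{i_1,\dots,i_l}(V_{i_1}\cdots V_{i_l}\Id)(z_s)\,\mathbf x^{i_1\dots i_l}_{s,t}\Big|\lesssim\big(\|V\|_{C^3_b}\|\mathbf x\|_{p;[s,t]}\big)^4.
\]
\item[\textbf{(R3)}] If $\varphi\in C_b^3$ is a one-form, then $\|\int\varphi(x)~\txtd\mathbf x\|_{p;I}\lesssim\|\varphi\|_{C_b^3}(1+\|\mathbf x\|_{p;I})^4$.
\end{itemize}
The second level of $\BB$ is denoted by $\mathbb B$. For $1/3<\gamma<H$ we use the controlled rough path norm of~\cite{GHN21},
\begin{align}\label{norm}
\|y,y'\|_{\mathscr D^\gamma_{\BB,\alpha}(J)}=\sup_J|y|_\alpha+\sup_J|y'|_{\alpha-\gamma}+[y']_{\gamma,\alpha-2\gamma}+[R]_{\gamma,\alpha-\gamma}+[R]_{2\gamma,\alpha-2\gamma}.
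\end{align}
Here $R_{s,t}=y_{s,t}-y'_sB_{s,t}$, and $[\,\cdot\,]_{\theta,\beta}$ is the $\theta$-H\"older seminorm on $J$ with values in $E_\beta$.

We also recall a fact from fractional calculus. For $f\in L^2(s,t)$, a suitable multiple $g$ of the function $v\mapsto\int_s^v(v-u)^{-1/2-H}f_u~\txtd u$ satisfies
\begin{align}\label{CM}
\int_s^r\cK(r-v)g_v~\txtd v=\int_s^rf_v~\txtd v\quad\text{for }r\in[s,t],\qquad\|g\|_{L^2(s,t)}\lesssim(t-s)^{1/2-H}\|f\|_{L^2(s,t)}.
\end{align}

\subsection{Conditional line integrals}
For $r\ge s$ let $m^s_r=\E_sB_r$. The path $m^s$ starts at $B_s$ and is absolutely continuous, with
\begin{align}\label{mdot}
\dot m^s_r=\int_{-\infty}^s\cK'(r-v)~\txtd W_v=O_*\big((r-s)^{H-1}\big).
\end{align}
The vector $B_r-m_r^s$ is independent of $\cF_s$ and has covariance $\varsigma(r-s)^2\Id$, where $\varsigma(r)^2=\int_0^r\cK^2$. Thus $\varsigma(r)$ is a constant multiple of $r^H$.

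\begin{definition}
Let $\xi$ be a standard Gaussian vector in $\R^d$, independent of $W$, and let $\bar\E$ denote integration over $\xi$ only. Let $E$ be a separable Banach space and let $\omega:\R^d\to L(\R^d,E)$ be continuous and of polynomial growth. For $I=[s,t]$ we set
\begin{align*}
\Phi^s_r(\omega)&=\bar\E\big[\omega\big(m_r^s+\varsigma(r-s)\xi\big)\big(\dot m_r^s+\varsigma'(r-s)\xi\big)\big],\\
\Lambda_I(\omega)&=\omega(B_s)(B_t-m_t^s)+\int_s^t\Phi_r^s(\omega)~\txtd r.
\end{align*}
With $u=u_I$, the size of the noise on $I$ is measured by $Z_I=1+Z_I^-+Z_I^+$, where
\begin{align*}
Z_I^-&=|I|^{-H}\int_s^t|\dot m_r^s|~\txtd r,\\
Z_I^+&=|I|^{-H}\Big(|B_u-m^s_u|+|B_t-m^s_t|+|B_t-m^u_t|+\int_u^t|\dot m^u_r-\dot m^s_r|~\txtd r\Big).
\end{align*}
\end{definition}

\begin{lemma}\label{lem:Lambda}
Let $I=[s,t]$.
\begin{enumerate}
\item Let $K\in\{I,I',I''\}$. Then $|B_K|\le Z_I|I|^H$. If $|\omega(x)|\le\sum_{l=0}^3a_l|x-B_{s_K}|^l$ for all $x$, then
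\[
|\Lambda_K(\omega)|\lesssim\sum_{l=0}^3a_l\big(Z_I|I|^H\big)^{l+1}.
\]
\item If $\omega$ is constant, then $\Lambda_I(\omega)=\omega B_I$. If $\omega(x)v=(x-B_s)\otimes v$, then $\Lambda_I(\omega)=\E_s\mathbb B_I$.
\item If $\omega$ is $\cF_s$-measurable and $|\omega(x)|\le C(1+|x-B_s|)$, then $\E_s[\Lambda_{I'}(\omega)+\Lambda_{I''}(\omega)-\Lambda_I(\omega)]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The bound on $B_K$ follows from the definition of $Z_I$. The curve $r\mapsto m_r^{s_K}+\varsigma(r-s_K)\xi$, $r\in K$, starts at $B_{s_K}$ and has length at most $C(1+|\xi|)Z_I|I|^H$. This gives the second bound.

(2) The first claim is clear. For the second form we compute
\[
\Lambda_I(\omega)=\int_s^t(m^s_r-B_s)\otimes\txtd m^s_r+\tfrac12\varsigma(t-s)^2\Id.
\]
On the diagonal this equals $\E_s\mathbb B_I$, because $\mathbb B_I^{ii}=\frac12(B_I^i)^2$. Off the diagonal we use \textbf{(R1)} and the conditional independence of the components of $B$.

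(3) Let $u=u_I$. The first term of each $\Lambda$ has conditional mean zero. It therefore suffices to show $\E_s\Phi^u_r(\omega)=\Phi^s_r(\omega)$ for $r>u$. Given $\cF_s$, the pair
\[
(\zeta,\zeta')=\big(m_r^u+\varsigma(r-u)\xi,\ \dot m_r^u+\varsigma'(r-u)\xi\big)
\]
is Gaussian with mean $(m_r^s,\dot m_r^s)$, and $\zeta$ has covariance $\varsigma(r-s)^2\Id$. Since $\varsigma\varsigma'=\frac12\cK^2$, the covariance between $\zeta$ and $\zeta'$ is $\Id$ times
\[
\int_s^u(\cK\cK')(r-v)~\txtd v+\tfrac12\cK(r-u)^2=(\varsigma\varsigma')(r-s).
\]
Regressing $\zeta'$ on $\zeta$ shows that these data determine $\E_s\bar\E[\omega(\zeta)\zeta']$. They do not depend on $u$, so we may replace $u$ by $s$.
\end{proof}

\begin{lemma}\label{lem:Z}
The variable $Z_I^-$ is $\cF_{s_I}$-measurable, while $Z_I^+$ is $\cF_{t_I}$-measurable and independent of $\cF_{s_I}$. We have $\PP(Z_I>r)\le Ce^{-cr^2}$. If $Z_I^w$ is obtained by replacing $\txtd W$ with $\txtd W+w~\txtd v$, where $w\in L^2(\R)$, then uniformly in $k$
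\begin{align}\label{shift}
\sum_{I\in\cD_k}|Z_I^w-Z_I|^2\lesssim\|w\|_{L^2(\R)}^2.
\end{align}
\end{lemma}

\begin{proof}
The variable $Z_I^+$ depends only on the increments of $W$ in $I$. The law of $Z_I$ does not depend on $I$, and Fernique's theorem gives the tail bound. For $I=[0,1]$, the shift changes $Z_I^+$ by at most $C\|w\|_{L^2(I)}$. Here we use $\cK\in L^2(0,1)$ and $\int_{1/2}^1|\cK'(r-v)|~\txtd r\le\cK(1/2-v)$ for $v<1/2$. The shift changes $Z_I^-$ by at most $\int_{-\infty}^0(\cK(-v)-\cK(1-v))|w_v|~\txtd v$. By scaling, we obtain for every $I$
\[
|Z_I^w-Z_I|\lesssim\sum_{n\ge0}(1+n)^{H-3/2}\|w\|_{L^2(I-n|I|)}.
\]
The weights are summable, so~\eqref{shift} follows from Young's convolution inequality.
\end{proof}

\section{Solution theory}\label{sec:sol}

In this section and the next one, $H\in(1/3,1/2)$ and Assumption~\ref{ass:U} holds.

\begin{assumption}\label{ass:G}
There are $\gamma\in(1/3,H)$, $\sigma\in[0,\gamma]$, $\delta\in[0,1)$ and $L>0$ with the following properties.
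\begin{enumerate}
\item The map $F:[0,1]\times E_\alpha\to E_{\alpha-\delta}$ is continuous and $|F(t,x)|_{\alpha-\delta}\le L(1+|x|_\alpha)$.
\item We have $|G(x)|_{\alpha-\sigma}\le L(1+|x|_\alpha)$. For $\theta\in[\sigma,\gamma]\cup[2\sigma,2\gamma]$, the map $G:E_{\alpha-\theta}\to E^d_{\alpha-\theta-\sigma}$ is Lipschitz with constant $L$.
\item The map $G:E_{\alpha-2\gamma}\to E^d_{\alpha-3\gamma}$ is twice Fr\'echet differentiable with bounded second derivative.
\end{enumerate}
\end{assumption}

Condition (3) only serves to identify the rough integral. No constant in Proposition~\ref{prop:apriori} or Theorem~\ref{thm:ibound} depends on it. A common hypothesis is that $G$ has bounded derivatives from $E_{\alpha-j\gamma}$ to $E^d_{\alpha-j\gamma-\sigma'}$ for $j=0,1,2$ and some $\sigma'<\gamma$. In that case (2) holds with $\sigma=\gamma$.

\begin{definition}\label{def:sol}
A maximal solution of~\eqref{main} consists of a stopping time $\tau$ with values in $(0,1]\cup\{\infty\}$ and an adapted continuous $E_\alpha$-valued process $y$ on $[0,1]\cap[0,\tau)$, such that almost surely the following hold. The norm~\eqref{norm} of $(y,G(y))$ is finite on compact subintervals. The path $y$ is unbounded if $\tau\le1$. For $K=[s,t]\subseteq[0,1]$ with $t<\tau$,
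\begin{align}\label{mild}
y_t=U_{t,s}y_s+\int_s^tU_{t,r}F(r,y_r)~\txtd r+\cI_K,\qquad\cI_K=\lim_{k\to\infty}\sum_{I\in\cD_k(K)}U_{t,s_I}\Gamma_I,
\end{align}
where $\Gamma_I=G(y_{s_I})B_I+DG(y_{s_I})G(y_{s_I})\mathbb B_I$ and the limit is taken in $E_{\alpha-3\gamma}$.
\end{definition}

\begin{remark}\label{rem:local}
We use the local theory of~\cite{GHN21}, see also~\cite{HN22}. On a monotone family of interpolation spaces, it provides a unique maximal solution under the following conditions. The drift $F$ is Lipschitz, and for some $\sigma'<\gamma$ and all $\beta\ge\alpha-2\gamma$ the map $G:E_\beta\to E^d_{\beta-\sigma'}$ is $C^3$ with derivatives bounded on bounded sets. Our estimates apply to every maximal solution and do not use uniqueness.
\end{remark}

We fix a maximal solution and write $R_{s,t}=y_{s,t}-G(y_s)B_{s,t}$. For $s<\tau$ we define the $\cF_s$-measurable one-form
\[
\omega_s(x)=G\big(y_s+G(y_s)(x-B_s)\big),\qquad x\in\R^d.
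\]
For $I=[s,t]$ with midpoint $u$, our substitute for $\Gamma_I$ is $\Xi_I=\Lambda_I(\omega_s)$. If $u<\tau$, then
\begin{align}\label{defect}
\begin{split}
&\Xi_{I'}+\Xi_{I''}-\Xi_I=D_I+Q_I,\\
&D_I=(\Lambda_{I'}+\Lambda_{I''}-\Lambda_I)(\omega_s),\qquad Q_I=\Lambda_{I''}(\omega_u-\omega_s).
\end{split}
\end{align}
The variable $D_I$ is defined as soon as $s<\tau$, and it is $\cF_t$-measurable. It does not change if we subtract the constant $G(y_s)$ from $\omega_s$. Lemma~\ref{lem:Lambda} and Assumption~\ref{ass:G} with $\theta=\sigma$ therefore give
\begin{align}\label{Dbound}
\E_sD_I=0,\qquad|D_I|_{\alpha-2\sigma}+|\Xi_I-G(y_s)B_I|_{\alpha-2\sigma}\lesssim(1+|y_s|_\alpha)Z_I^2|I|^{2H}.
\end{align}
To estimate $Q_I$, we will use that the arguments of $G$ in $\omega_u(x)$ and $\omega_s(x)$ differ by
\begin{align}\label{argdiff}
R_{s,u}+\big(G(y_u)-G(y_s)\big)(x-B_u).
\end{align}

The next lemma shows that $\Xi$ and $\Gamma$ define the same integral. It also expresses the rough convolution through this integral.

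\begin{lemma}\label{lem:sewing}
Let $K=[s,t]$ be dyadic. On $\{t<\tau\}$ the limit $S_K=\lim_k\sum_{I\in\cD_k(K)}\Gamma_I$ exists in $E_{\alpha-3\gamma}$, and $\sum_{I\in\cD_k(K)}\Xi_I\to S_K$ in probability. Moreover,
\begin{align}\label{series}
\cI_K=U_{t,s}S_K+\sum_{k\ge0}\sum_{I\in\cD_k(K)}(U_{t,u_I}-U_{t,s_I})S_{I''}.
\end{align}
\end{lemma}

\begin{proof}
By Assumption~\ref{ass:G} (3), the pair $(G(y),DG(y)G(y))$ is a controlled path in the single space $E_{\alpha-3\gamma}$. By the classical sewing lemma~\cite[Chapter 4]{FH20}, the Riemann sums of $\Gamma$ over any $I\subseteq K$ converge. They are also bounded by a random multiple of $|I|^\gamma$.

Taylor's formula and Lemma~\ref{lem:Lambda} give, in $E_{\alpha-3\gamma}$,
\begin{align}\label{compare}
\Gamma_I-\Xi_I=DG(y_{s_I})G(y_{s_I})\big(\mathbb B_I-\E_{s_I}\mathbb B_I\big)+O\big((1+|y_{s_I}|_\alpha)^2Z_I^3|I|^{3H}\big).
\end{align}
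We multiply by the indicator of $\{s_I<\tau,\ |y_{s_I}|_\alpha\le n\}$ and sum over $I\in\cD_k(K)$. The first terms are martingale differences, so their sum is $O(2^{k(1/2-2H)})$ in $L^2$. The second terms sum to $O(2^{k(1-3H)})$ in $L^1$. As $n$ is arbitrary, the convergence in probability follows.

Finally, for $\tilde I\in\cD_n(K)$ the difference $U_{t,s_{\tilde I}}-U_{t,s}$ is the telescoping sum of $U_{t,u_I}-U_{t,s_I}$ over those $I\in\cD(K)$ with $\tilde I\subseteq I''$. This is~\eqref{series} for the Riemann sums of generation $n$. By~\eqref{regularity}, the norm of $U_{t,u_I}-U_{t,s_I}$ on $E_{\alpha-3\gamma}$ is at most $C|I|/(t-u_I)$. Hence generation $k$ contributes $O((k+1)2^{-k\gamma})$, uniformly in $n$. We conclude by dominated convergence.
\end{proof}

We now describe the intervals on which the solution obeys a linear bound. Let $\varepsilon\in(0,1)$ be a parameter, to be fixed in Proposition~\ref{prop:apriori}, and set
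\[
\eta=\tfrac12(H-\gamma),\qquad M=4C_U,\qquad z_j=\varepsilon2^{j(H-\sigma)},\qquad x_{j,k}=2^{\eta k}z_j.
\]
Let $j_0$ be the least $j$ such that $z_j\ge1$ and $2^{-j(1-\max\{\delta,2\gamma\})}\le\varepsilon$.

\begin{definition}\label{def:good}
Let $J=[a,b]\in\cD_j$ and set $\rho_J=M(1+|y_a|_\alpha)$ on $\{a<\tau\}$. For $I\in\cD_k(J)$ let
\[
d_I=\rho_J^{-1}|I|^{-2H}D_I\quad\text{on }\{s_I<\tau,\ 1+|y_{s_I}|_\alpha\le\rho_J\},
\]
and $d_I=0$ otherwise. Let $\chi_I$ be the indicator of $\{\max(Z_I^-,Z_I^+)\le2x_{j,k}^{1/2}\}$, and put $e_I=\chi_Id_I-\E_{s_I}[\chi_Id_I]$. We call $J$ \emph{good} if $j\ge j_0$ and the following hold for every $k\ge0$.
\begin{itemize}
\item[(a)] We have $\sum_{I\in\cD_k(J)}(Z_I-x_{j,k}^{1/2})_+^2\le x_{j,k}^2$.
\item[(b)] For all $l\le k$ and $K\in\cD_l(J)$ we have $\big|\sum_{I\in\cD_{k-l}(K)}e_I\big|_{\alpha-2\sigma}\le x_{j,k}^22^{(k-l)/2}$.
\end{itemize}
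All other dyadic intervals are called \emph{bad}.
\end{definition}

\begin{lemma}\label{lem:good}
Let $J$ be good, $h=|J|$ and $\lambda_K=|K|/h$. Then for $K\in\cD(J)$, with a constant independent of $\varepsilon$,
\begin{align}
h^{-\sigma}Z_K|K|^H&\le2\varepsilon\lambda_K^{\gamma+\eta},\label{good1}\\
h^{-2\sigma}\sum_{n\ge0}\Big|\sum_{I\in\cD_n(K)}|I|^{2H}d_I\Big|_{\alpha-2\sigma}&\lesssim\varepsilon^2\lambda_K^{2\gamma+2\eta}.\label{good2}
\end{align}
\end{lemma}

\begin{proof}
Let $I\in\cD_k(J)$ and $x=x_{j,k}\ge1$. By (a) we have $Z_I\le2x$. This is~\eqref{good1}, since $H-\eta=\gamma+\eta$. Next we write
\[
d_I=e_I+\E_{s_I}[\chi_Id_I]+(1-\chi_I)d_I.
\]
By~\eqref{Dbound}, the last term is bounded by $CZ_I^2\one_{Z_I>2\sqrt x}\le4C(Z_I-\sqrt x)_+^2$. The middle term vanishes if $Z_I^->2\sqrt x$. Otherwise it equals $-\E_{s_I}[d_I\one_{Z_I^+>2\sqrt x}]$, because $\E_{s_I}d_I=0$. By Lemma~\ref{lem:Z}, its norm is then at most
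\[
C\,\E\big[(Z_I^+)^2\one_{Z_I^+>2\sqrt x}\big]\lesssim x^{-1/\eta}\le2^{-k}.
\]
For $K\in\cD_l(J)$, conditions (a) and (b) thus give $|\sum_{I\in\cD_{k-l}(K)}d_I|_{\alpha-2\sigma}\lesssim x^22^{(k-l)/2}$. The left-hand side of~\eqref{good2} is therefore at most $C\varepsilon^2\sum_{k\ge l}2^{-2(\gamma+\eta)k}2^{(k-l)/2}$. Since $2\gamma>1/2$, the claim follows.
\end{proof}

To obtain the exponent in~\eqref{intro:tail}, we adapt the norms to the length $h\le1$ of the interval, in the manner of the $K$-functional of interpolation theory. For $i=0,1,2,3$ let
\[
\|x\|_i=\inf\Big\{\sum_lh^{-\theta_l}|x_l|_{\alpha-\theta_l}~:~x=\sum_lx_l,\ \theta_l\in[i\sigma,i\gamma]\Big\},
\]
where the sums are finite. Then $\|x\|_0=|x|_\alpha$ and $|x|_{\alpha-i\gamma}\lesssim\|x\|_i\le h^{-i\gamma}|x|_{\alpha-i\gamma}$.

\begin{lemma}\label{lem:norms}
Let $s<u<t\le s+h$, $0\le i\le2$ and $0\le j\le3$. Uniformly in $h$,
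\begin{align}
\|U_{t,s}x\|_i&\lesssim\big(\tfrac{t-s}h\big)^{(i-j)\gamma}\|x\|_j&&\text{if }i\le j,\label{U1}\\
\|(U_{t,s}-\Id)x\|_i&\lesssim\big(\tfrac{t-s}h\big)^{(i-j)\gamma}\|x\|_j&&\text{if }i\ge j,\label{U2}\\
\|(U_{t,u}-U_{t,s})x\|_i&\lesssim\tfrac{u-s}{t-u}\big(\tfrac{t-u}h\big)^{(i-j)\gamma}\|x\|_j,\label{U3}\\
\|G(x)-G(x')\|_{i+1}&\lesssim h^{-\sigma}\|x-x'\|_i&&\text{if }i\ge1\text{ and }x,x'\in E_{\alpha-\sigma}.\label{GLip}
\end{align}
\end{lemma}

\begin{proof}
Given $\theta\in[j\sigma,j\gamma]$, set $\theta'=\theta i/j$ if $i<j$ and $\theta'=\theta+(i-j)\gamma$ otherwise. Then $\theta'\in[i\sigma,i\gamma]$ and $(i-j)\gamma\le\theta'-\theta\le1$. The first three bounds follow by applying~\eqref{regularity} from $E_{\alpha-\theta}$ to $E_{\alpha-\theta'}$ to each summand of $x$. For~\eqref{U3} we factor $U_{t,u}(\Id-U_{u,s})$ through $E_{\alpha-\theta-1}$.

For~\eqref{GLip}, let $x-x'=\sum x_l$ with the $\theta_l$ in increasing order. Then $x'+x_1+\dots+x_l\in E_{\alpha-\theta_l}$. Adding $x_l$ changes $G$ by at most $L|x_l|_{\alpha-\theta_l}$ in $E_{\alpha-\theta_l-\sigma}$, and $\theta_l+\sigma\in[(i+1)\sigma,(i+1)\gamma]$.
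\end{proof}

\begin{proposition}\label{prop:apriori}
Under Assumptions~\ref{ass:U} and~\ref{ass:G} there is $\varepsilon>0$ such that almost surely the following holds. If $J=[a,b]$ is good and $a<\tau$, then $b<\tau$ and $\sup_J(1+|y|_\alpha)\le\rho_J$. Moreover, for $K\in\cD(J)$,
\begin{align}\label{localholder}
|y_K|_{\alpha-\gamma}\lesssim\rho_J\big(|K|/|J|\big)^\gamma,\qquad|R_K|_{\alpha-2\gamma}\lesssim\rho_J\big(|K|/|J|\big)^{2\gamma}.
\end{align}
\end{proposition}

\begin{proof}
Write $\rho=\rho_J$, $h=|J|$ and $\lambda_K=|K|/h$. Let $b'\in(a,b]$ be such that $b'<\tau$ and $1+|y|_\alpha\le\rho$ on $[a,b']$. Below, $K=[s,t]$ ranges over the elements of $\cD(J)$ contained in $[a,b']$. The implicit constants do not depend on $\varepsilon$, $J$ or $b'$. By Definition~\ref{def:sol}, the quantity
\[
\Theta=\sup_K\big(\lambda_K^{-\gamma}\|y_K\|_1+\lambda_K^{-2\gamma}\|R_K\|_2\big)
\]
is finite.

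\textbf{Step one:} We decompose $S_K$. With $u=u_K$, it follows from~\eqref{argdiff} and two applications of~\eqref{GLip} that
\[
\|\omega_u(x)-\omega_s(x)\|_3\lesssim h^{-\sigma}\Theta\big(\lambda_K^{2\gamma}+h^{-\sigma}\lambda_K^\gamma|x-B_u|\big).
\]
Lemma~\ref{lem:Lambda} (1) and~\eqref{good1} then give $\|Q_K\|_3\lesssim\varepsilon\Theta\lambda_K^{3\gamma+\eta}$. Since $3\gamma>1$, these bounds are summable over dyadic subintervals. We set
\[
S_K^1=G(y_s)B_K,\qquad S_K^2=\Xi_K-S_K^1+\sum_{n\ge0}\sum_{I\in\cD_n(K)}D_I,\qquad S_K^3=\sum_{I\in\cD(K)}Q_I.
\]
For $I\subseteq[a,b']$ we have $D_I=\rho|I|^{2H}d_I$. Hence~\eqref{Dbound} and Lemma~\ref{lem:good} show that the series converge and that
\begin{align}\label{Sj}
\|S_K^j\|_j\lesssim\varepsilon(\rho+\Theta)\lambda_K^{j\gamma+\eta},\qquad j=1,2,3.
\end{align}
By Lemma~\ref{lem:sewing}, a subsequence of the Riemann sums of $\Xi$ converges almost surely to $S_K$. Together with~\eqref{defect} this gives $S_K=S_K^1+S_K^2+S_K^3$.

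\textbf{Step two:} We estimate the convolution. Let $I$ be the $l$-th element of $\cD_k(K)$ from the right, so that $t-u_I=(l-\frac12)|I|$ and $l\lambda_I\le\lambda_K$. For $i\le2$ and $1\le j\le3$, the bounds~\eqref{U3} and~\eqref{Sj} yield
\[
\|(U_{t,u_I}-U_{t,s_I})S^j_{I''}\|_i\lesssim\varepsilon(\rho+\Theta)\,l^{-1+(i-j)\gamma}\lambda_I^{i\gamma+\eta}\le\varepsilon(\rho+\Theta)\,l^{-1}2^{-k\eta}\lambda_K^{i\gamma+\eta}.
\]
This is summable over $l\le2^k$ and $k\ge0$. We insert it into~\eqref{series} and apply~\eqref{U1} to $U_{t,s}S_K^2$ and $U_{t,s}S^3_K$. The result is
\begin{align}\label{conv}
\|\cI_K-U_{t,s}S_K^1\|_i\lesssim\varepsilon(\rho+\Theta)\lambda_K^{i\gamma+\eta},\qquad i=0,1,2.
\end{align}
For the drift, \eqref{regularity} and the choice of $j_0$ give, for any $[s,t]\subseteq[a,b']$ and $i\le2$,
\begin{align}\label{drift}
\Big\|\int_s^tU_{t,r}F(r,y_r)~\txtd r\Big\|_i\lesssim\rho h^{-i\gamma}(t-s)^{1-(\delta-i\gamma)_+}\le\varepsilon\rho\big(\tfrac{t-s}h\big)^{i\gamma}.
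\end{align}

\textbf{Step three:} We close the estimate. By~\eqref{mild},
\[
R_K=(U_{t,s}-\Id)(y_s+S_K^1)+\int_s^tU_{t,r}F(r,y_r)~\txtd r+\big(\cI_K-U_{t,s}S_K^1\big),
\]
and $y_K=S_K^1+R_K$. From~\eqref{U2} and~\eqref{Sj}--\eqref{drift} we obtain $\Theta\le C(\rho+\varepsilon\Theta)$. Thus $\Theta\lesssim\rho$ if $\varepsilon$ is small.

Now~\eqref{U1}, \eqref{Sj} and~\eqref{conv} give $|\cI_K|_\alpha\lesssim\varepsilon\rho\lambda_K^\eta$. If $t\in(a,b']$ is a dyadic point, then $[a,t]$ is a union of elements of $\cD(J)$ of distinct lengths. Iterating~\eqref{mild} along them, we find
\[
1+|y_t|_\alpha\le1+C_U|y_a|_\alpha+C\varepsilon\rho\le\rho/2
\]
for small $\varepsilon$. By continuity this holds on all of $[a,b']$. Consequently $1+|y|_\alpha$ cannot reach the value $\rho$ in $J\cap[0,\tau)$. It follows that $b<\tau$. We may then take $b'=b$, and $\Theta\lesssim\rho$ gives~\eqref{localholder}.
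\end{proof}

\section{Integrable bounds}\label{sec:ibound}

We fix $\varepsilon$ as in Proposition~\ref{prop:apriori}. It remains to show that bad intervals are rare.

\begin{proposition}\label{prop:count}
The total number $N$ of bad intervals satisfies $\PP(N>r)\le C\exp(-cr^{1+2(H-\sigma)})$ for all $r\ge0$.
\end{proposition}

\begin{proof}
For $j\ge j_0$, let $N_j^a$ and $N_j^b$ count the intervals in $\cD_j$ which violate (a) and (b), respectively.

\textbf{Step one:} Define $f_j\ge0$ by
\[
f_j^2=\sum_{k\ge0}2^{-2\eta k}\sum_{I\in\cD_{j+k}}\big(Z_I-x_{j,k}^{1/2}\big)_+^2.
\]
Then $z_j^2N_j^a\le f_j^2$. By Lemma~\ref{lem:Z} we have $\E f_j^2\lesssim\sum_k2^{j+k}e^{-cx_{j,k}}\le C$, uniformly in $j$. By~\eqref{shift}, the functional $f_j$ is Lipschitz in the Cameron--Martin directions of $W$, again uniformly in $j$. Gaussian concentration~\cite[Section 4.5]{Bog98} therefore gives $\E\exp(cz_j^2N_j^a)\le C$.

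\textbf{Step two:} Let $J=[a,b]\in\cD_j$. The variables $e_I$, $I\in\cD_k(J)$, are martingale differences, and by~\eqref{Dbound} they are bounded by $Cx_{j,k}$. We apply~\eqref{pinelis} conditionally on $\cF_a$ and obtain
\[
\PP\big(J\text{ violates (b)}~\big|~\cF_a\big)\le\sum_{k\ge0}2^{k+2}e^{-cx_{j,k}^2}\le Ce^{-2c_1z_j^2}
\]
for some $c_1>0$. The event on the left belongs to $\cF_b$. Successive conditioning thus yields
\[
\E\exp(c_1z_j^2N_j^b)\le\big(1+Ce^{-c_1z_j^2}\big)^{2^j}\le C.
\]

\textbf{Step three:} Let $\mu=2(H-\sigma)$ and let $N_j$ be the number of bad intervals in $\cD_j$. By the previous steps and the Cauchy--Schwarz inequality, $\E\exp(c2^{\mu j}N_j)\le C$ for $j\ge j_0$. For $j<j_0$ this is trivial. Jensen's inequality with the weights $(1-2^{-\mu})2^{-\mu(j-i)}$, $j\ge i$, gives
\[
\E\exp\Big(c(1-2^{-\mu})2^{\mu i}\sum_{j\ge i}N_j\Big)\le C\qquad\text{for all }i\ge0.
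\]
Since $\sum_{j<i}N_j<2^i$, Markov's inequality shows that $\PP(N\ge2^{i+1})\le C\exp(-c2^{(1+\mu)i})$.
\end{proof}

We arrive at our main positive result.

\begin{theorem}\label{thm:ibound}
Let $H\in(1/3,1/2)$ and let Assumptions~\ref{ass:U} and~\ref{ass:G} hold. Then every maximal solution of~\eqref{main} almost surely exists on all of $[0,1]$, and for $r\ge0$
\[
\PP\Big(\|y,G(y)\|_{\mathscr D^\gamma_{\BB,\alpha}([0,1])}>(1+|y_0|_\alpha)e^{r}\Big)\le C\exp\big(-c\,r^{1+2(H-\sigma)}\big).
\]
The constants depend only on $H,d,\gamma,\sigma,\delta,L$ and on the constants in Assumption~\ref{ass:U}. In particular, for deterministic $y_0$ and every $q\in[1,\infty)$,
\[
\E\,\|y,G(y)\|_{\mathscr D^\gamma_{\BB,\alpha}([0,1])}^q\le C_q(1+|y_0|_\alpha)^q.
\]
\end{theorem}

\begin{proof}
We start from $[0,1]$ and bisect every bad interval that we encounter. Since $N<\infty$, this ends with a partition into at most $N+1$ good intervals, each of length at least $2^{-N}$. We apply Proposition~\ref{prop:apriori} to them from left to right. This gives $\tau=\infty$ and
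\[
\sup_{[0,1]}(1+|y|_\alpha)\le M^{N+1}(1+|y_0|_\alpha).
\]
Let $[B]_\gamma$ be the H\"older seminorm of $B$ on $[0,1]$, and set $\bar\rho=(2M)^{N+1}(1+|y_0|_\alpha)(1+[B]_\gamma)$. For every dyadic $K$ we have
\[
|y_K|_{\alpha-\gamma}\lesssim\bar\rho|K|^\gamma,\qquad|R_K|_{\alpha-2\gamma}\lesssim\bar\rho|K|^{2\gamma}.
\]
Indeed, this follows from~\eqref{localholder} if $|K|\le2^{-N}$, and from the supremum bound otherwise.

An interval $[s,t]$ with dyadic endpoints can be partitioned into dyadic intervals $K$, with at most two of each length. Hence $[y]_{\gamma,\alpha-\gamma}\lesssim\bar\rho$. By Assumption~\ref{ass:G}, the first four terms of~\eqref{norm} are then bounded by $C\bar\rho$. The identity
\[
R_{s,t}=\sum_K\big(R_K+(G(y_{s_K})-G(y_s))B_K\big)
\]
bounds the last one by $C\bar\rho(1+[B]_\gamma)$. The tail estimate follows from Proposition~\ref{prop:count} and the Gaussian tail of $[B]_\gamma$. It implies the moment bounds because $\sigma<H$.
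\end{proof}

\begin{corollary}\label{cor:rde}
Let $H\in(1/3,1/2)$ and $y_0\in\R^n$. Let $F:\R^n\to\R^n$ be locally Lipschitz and of linear growth, and let $G:\R^n\to L(\R^d,\R^n)$ be $C^3$ and globally Lipschitz. Then the solution of $\txtd y=F(y)~\txtd t+G(y)~\txtd\BB$ is almost surely global, and
\[
\PP\Big(\sup_{t\le1}|y_t|>(1+|y_0|)e^r\Big)\le C\exp(-cr^{1+2H}).
\]
No growth condition on $D^2G$ or $D^3G$ is needed.
\end{corollary}

\begin{proof}
Take $E_\beta=\R^n$, $U=\Id$ and $\sigma=0$. Let $\chi$ be smooth, compactly supported and equal to $1$ on the unit ball. The coefficients $\chi(\cdot/\rho)F$ and $\chi(\cdot/\rho)G$ satisfy Assumption~\ref{ass:G} with $L$ independent of $\rho\ge1$. For $\rho>(1+|y_0|)e^r$, the truncation does not affect the event in the statement. Hence Theorem~\ref{thm:ibound} gives the bound, and letting $r\to\infty$ excludes explosion.
\end{proof}

\begin{corollary}
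Let $1/3<\gamma<H<1/2$ and $12n<\nu<\infty$. Let $a_1,\dots,a_d$ be smooth functions on the torus $\mathbb T^n$. Let $f:\R^m\to\R^m$ be Lipschitz, and let $g_1,\dots,g_d:\R^m\to\R^m$ be smooth with bounded derivatives of every positive order. Then for $u_0\in H^{4\gamma,\nu}(\mathbb T^n;\R^m)$ the system
\[
\txtd u=\big(\Delta u+f(u)\big)~\txtd t+\sum_{i=1}^da_i\,g_i(u)~\txtd\BB^i
\]
has almost surely a unique global solution, and $\sup_{t\le1}|u_t|_{H^{4\gamma,\nu}}$ has moments of all orders.
\end{corollary}

\begin{proof}
Take $A=\Delta-1$, $F(u)=u+f(u)$, $E_\beta=H^{2\beta,\nu}$, $\alpha=\delta=2\gamma$ and $\sigma=\gamma$. Both $F$ and $G$ are Lipschitz on $E_0=L^\nu$, and $G$ has linear growth on $W^{1,\nu}$. Since $2\gamma<1<4\gamma$, conditions (1) and (2) of Assumption~\ref{ass:G} hold. The map $G$ is $C^3$ with bounded derivatives from $L^\nu$ to $L^{\nu/4}\subset E_{-1/8}$, which gives (3). For $\beta>1/8$ we have $2\beta>n/\nu$, so $G$ is smooth on $E_\beta$ with derivatives bounded on bounded sets. Thus Remark~\ref{rem:local} applies with $\sigma'=1/4$, and Theorem~\ref{thm:ibound} completes the proof.
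\end{proof}

\section{The critical Hurst index}\label{sec:critical}

In this section $H=1/3$, and we consider $\txtd y=G(y)~\txtd\BB$ in finite dimensions. We keep the notations $R$, $\Xi$, $D$ and $Q$. Our bounds for the sum of the $Q_I$ are now the same in every generation. We therefore need to show that only logarithmically many generations matter. This follows from a cancellation in the terms of third order.

\begin{lemma}\label{lem:odd}
Let $\Pi_I$ be either a fixed component of the third level of $\BB_I$, or $\Lambda_I(\omega)$ with $\omega(x)v=(x-B_{s_I})^i(x-B_{s_I})^jv^k$ for fixed $i,j,k$. There is $\epsilon>0$ such that the sum of $\Pi_I$ over $n$ consecutive intervals of length $\ell$ is $O_*(\ell n^{1-\epsilon})$.
\end{lemma}

\begin{proof}
By scaling we take $\ell=1$. The variables $\Pi_I$ belong to the sum of the Wiener chaoses of order at most three, so an $L^2$ bound is enough. They form a stationary sequence, and $\Pi_I$ is $\cF_{t_I}$-measurable. It therefore suffices to prove that $\|\E_{-l}\Pi_{[0,1]}\|_{L^2}$ decays polynomially in $l$.

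Let $g_1,g_2,g_3$ be Wiener integrals and $\bar g_i=\E_{-l}g_i$. Then $\E_{-l}[g_1g_2g_3]$ is the sum of $\bar g_1\bar g_2\bar g_3$ and of three terms of the form $\bar g_1\operatorname{Cov}(g_2-\bar g_2,g_3-\bar g_3)$. Each term contains a factor $\bar g_i$. If $g_i$ is one of $B_{r,r'}$, $m^0_r$ and $\dot m^0_r$ with $r,r'\in[0,1]$, then $\bar g_i=O_*(l^{H-1})$ by~\eqref{mdot}.

The variable $\Lambda_{[0,1]}(\omega)$ is an integral of products of one or three such factors. We thus obtain the bound $Cl^{H-1}$ for it. For the third level of $\BB$ we interpolate $B$ linearly on $n'$ intervals. By \textbf{(R1)} this gives the bound $C((n')^{-c}+(n')^3l^{H-1})$, and we let $n'$ be a small power of $l$.
\end{proof}

\begin{lemma}\label{lem:critical}
Let $J=[a,b]$ be dyadic and $N\ge1$. Let $y_a$ and $G$ be $\cF_a$-measurable, with $\|G\|_{C^1_b}\le L$ and $\|G\|_{C_b^4}\le2^N$. Then, with constants independent of $N$ and $J$,
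\[
\min\Big\{1,\sup_{t\in J}|y_t-y_a|\Big\}=O_*\big(|J|^{1/3}+N|J|\big).
\]
\end{lemma}

\begin{proof}
\textbf{Step one:} We claim that for some $\epsilon\in(0,1)$, all $K\in\cD(J)$ and $2^{-k}\le|K|$,
\begin{align}\label{fine}
y_K-\sum_{I\in\cD_k,\,I\subseteq K}\Xi_I=O_*\big(2^{5N-\epsilon k}\big).
\end{align}
We expand $y_I$ by \textbf{(R2)}, and $\Xi_I$ by Taylor's formula and Lemma~\ref{lem:Lambda}. This gives
\[
y_I-\Xi_I=(DG\,G)(y_{s_I})\big(\mathbb B_I-\E_{s_I}\mathbb B_I\big)+\sum_\Pi\varphi_\Pi(y_{s_I})\Pi_I+O_*\big(2^{4N}|I|^{4/3}\big).
\]
Here $\Pi$ runs through the variables of Lemma~\ref{lem:odd}, and $\|\varphi_\Pi\|_{C^1_b}\lesssim2^N$. The first terms are martingale differences and sum to $O_*(2^{-k/6})$. The last terms sum to $O_*(2^{4N-k/3})$.

For the middle terms we form blocks of $n=2^{\lfloor k/2\rfloor}$ intervals and freeze $y$ at the start of each block. By \textbf{(R2)} we have $y_{r,r'}=O_*(2^{4N}|r-r'|^{1/3})$, so the freezing costs $O_*(2^{5N-k/6})$ in total. By Lemma~\ref{lem:odd}, the frozen sum is $O_*(2^Nn^{-\epsilon})$. If $K$ is shorter than a block, we use the trivial bound $O_*(2^Nn2^{-k})$ instead. This proves~\eqref{fine}.

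\textbf{Step two:} Let $k_*=\lceil13N/\epsilon\rceil$, and let $\cA(K)$ be the sum of $|Q_I|$ over all $I\in\cD(K)$ with $|I|>2^{-k_*}$. We claim that for $K\in\cD(J)$
\begin{align}\label{RMA}
|R_K|\le\cM_K+\cA(K),\qquad\text{where }\cM_K=O_*(|K|^{2/3}).
\end{align}
If $|K|<2^{-12N}$, then \textbf{(R2)} allows us to take $\cM_K=|R_K|$. Otherwise we combine~\eqref{defect} with~\eqref{fine} for $k=k_*$. The error in~\eqref{fine} is then $O_*(2^{-8N})=O_*(|K|^{2/3})$. As in~\eqref{Dbound}, the variables $\Xi_I-G(y_{s_I})B_I$ and $D_I$ are $O_*(|I|^{2/3})$, and $\E_{s_I}D_I=0$. Burkholder's inequality gives $\sum_{I\in\cD_l(K)}D_I=O_*(2^{-l/6}|K|^{2/3})$. Summing over $l$ proves~\eqref{RMA}.

\textbf{Step three:} Put $\zeta_I=Z_I|I|^{1/3}$ and
\[
\zeta=\sum_{l\ge0}\max_{I\in\cD_l(J)}\zeta_I,\qquad\cM=\sum_{l\ge0}\max_{I\in\cD_l(J)}\cM_I.
\]
Bounding the maxima by $\ell^q$ norms with $q>3$, we see that $\zeta+\cM=O_*(|J|^{1/3})$. By~\eqref{argdiff} and Lemma~\ref{lem:Lambda},
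\[
|Q_I|\lesssim\zeta_I|R_{I'}|+\zeta_I^2|y_{I'}|\lesssim(\zeta_I+\zeta_I^2)|R_{I'}|+\zeta_I^3.
\]
We insert~\eqref{RMA} and note that $\sum_{I\in\cD_l(J)}\cA(I')\le\cA(J)$ for every $l$. On $\{\zeta\le1\}$ this yields
\[
\cA(J)\le C_1\zeta\,\cA(J)+C_1\sum_{I\in\cD(J),\,|I|>2^{-k_*}}\big(\zeta_I\cM_{I'}+\zeta_I^3\big)
\]
for some $C_1\ge1$. Each summand is $O_*(|I|)$, so the sum is $O_*(N|J|)$. Hence $\cA(J)\one_{2C_1\zeta\le1}=O_*(N|J|)$. By~\eqref{RMA} and dyadic chaining, $\sup_J|y-y_a|\lesssim\zeta+\cM+\cA(J)$. On the remaining event we use $1\le2C_1\zeta$.
\end{proof}

\begin{theorem}\label{thm:critical}
Let $H=1/3$. Let $G:\R^n\to L(\R^d,\R^n)$ be $C^4$ and globally Lipschitz, and let its derivatives up to order four grow at most polynomially. Then for every $y_0\in\R^n$ the solution of $\txtd y=G(y)~\txtd\BB$ is almost surely global.
\end{theorem}

\begin{proof}
By scaling it suffices to show that the explosion time satisfies $\PP(\tau\le1)=0$. Let $N$ be a power of $4$, and divide $[0,1]$ into dyadic intervals $J=[a,b]$ of length $N^{-3/2}$. Let $\chi$ be smooth, compactly supported and equal to $1$ on the ball of radius $2$.

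On the event that $a<\tau$ and $\rho:=1+|y_a|\le2^N$, let $z$ solve the equation on $J$ with coefficient $\chi(z)G(\rho z)/\rho$ and with $z_a=y_a/\rho$. We set $\Delta_J=\min\{1,\sup_J|z-z_a|\}$ on this event and $\Delta_J=0$ elsewhere. The new coefficient is bounded by $C$ in $C_b^1$ and by $2^{CN}$ in $C_b^4$. Lemma~\ref{lem:critical} gives $\Delta_J=O_*(N^{-1/2})$, and therefore
\begin{align}\label{Delta}
\PP\big(\max_J\Delta_J=1\big)\to0\quad\text{as }N\to\infty,\qquad\E\sum_J\Delta_J^2\lesssim N^{1/2}.
\end{align}
If $a<\tau$, $\rho\le2^N$ and $\Delta_J<1$, then $y=\rho z$ on $J$. In this case $b<\tau$ and $1+|y_b|\le e^{\Delta_J}(1+|y_a|)$.

Fix $\vartheta>0$. Suppose that $\tau\le1$, that $\max_J\Delta_J<1$, and that $1+|y|\le2^{N/2}$ on $[0,(\tau-\vartheta)_+]$. At the last grid point before $\tau$ we must have $1+|y|>2^N$. Hence the sum of $\Delta_J$ over at most $\vartheta N^{3/2}+1$ intervals is at least $\frac N2\log2$. For large $N$, the Cauchy--Schwarz inequality gives $\sum_J\Delta_J^2\ge cN^{1/2}/\vartheta$. By~\eqref{Delta}, this has probability at most $C\vartheta$. Letting $N\to\infty$, we obtain $\PP(\tau\le1)\le C\vartheta$. Since $\vartheta$ is arbitrary, the proof is complete.
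\end{proof}

\section{Explosion}\label{sec:explosion}

Let $H\in(1/4,1/3)$. We consider~\eqref{example} on $[0,\infty)$ with an $\cF_0$-measurable initial point, and denote the explosion time by $\tau$. On every strip $\{|Y|\le\rho\}$ the vector fields and their derivatives are bounded. The solution therefore exists as long as $Y$ stays bounded. We fix $\kappa\in(0,1/12)$ such that
\begin{align}\label{kappa}
(1-\kappa)\Big(\frac1H-2\Big)>1+\kappa,\qquad\frac1{2H}+4\kappa<2.
\end{align}
The first inequality can be met because $H<1/3$, and the second one because $H>1/4$. Below, $\rho\ge1$ is a large parameter, and the constants depend neither on $\rho$ nor on the initial point.

We begin with a pathwise expansion. Its second order term is a square, and this is the source of the drift.

\begin{lemma}\label{lem:step}
Let $\theta\in\R$, $\rho/2\le|\lambda|\le4\rho$ and $\phi_r=\theta+\lambda B^1_{s,r}$. Set
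\[
\cC+\txti\cS=\int_s^te^{\txti\phi_r}~\txtd B_r^2,\qquad w=\rho^{-1}\big(1+\rho\|\BB\|_{p;[s,t]}\big)^4,
\]
where the integral is a rough integral. Then $|\cC|+|\cS|\lesssim w$. Moreover, there is $c_0\in(0,1)$ such that if $w\le c_0$, the solution with $(X_s,Y_s)=(\theta,\lambda)$ exists on $[s,t]$ and satisfies
\[
|Y_t-\lambda|\lesssim w,\qquad|X_t-\phi_t-\cC|\lesssim w^2,\qquad\big|Y_t-\lambda-\cS-\tfrac12\cC^2\big|\lesssim w^3.
\]
\end{lemma}

\begin{proof}
We regard $\cC$ and $\cS$ as functions of the upper limit. The path $\lambda(B^1_{s,\cdot},\cC,\cS)$ is the integral of the one-form $(\txtd x^1,\cos(\theta+x^1)\txtd x^2,\sin(\theta+x^1)\txtd x^2)$ along $\lambda B_{s,\cdot}$. By \textbf{(R3)}, the rough path over $(B^1,\cC,\cS)$ has norm at most $Cw$. The chain rule for geometric rough paths shows that $a=X-\phi$ and $b=Y-\lambda$ solve
\[
\txtd a=b~\txtd B^1+\cos a~\txtd\cC-\sin a~\txtd\cS,\qquad\txtd b=\sin a~\txtd\cC+\cos a~\txtd\cS,\qquad a_s=b_s=0.
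\]
We truncate these vector fields outside the unit ball and apply \textbf{(R2)}. For small $w$, the solution stays in this ball. At the origin, the first order terms of the expansions of $a$ and $b$ are $\cC$ and $\cS$. The only second order term for $b$ is $\int\cC~\txtd\cC=\frac12\cC^2$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $v\le s<t$ and $\phi_r=\theta+\lambda B^1_{v,r}$, where $\theta$ and $\lambda$ are $\cF_v$-measurable and $\rho/2\le|\lambda|\le4\rho$. Then
\begin{align}\label{mean}
\E_v\int_s^te^{\txti\phi_r}~\txtd B_r^2=\int_s^t\exp\Big(\txti\theta+\txti\lambda(m^{v,1}_r-B_v^1)-\tfrac12\lambda^2\varsigma(r-v)^2\Big)\dot m_r^{v,2}~\txtd r.
\end{align}
If $v=s$ and $\rho(t-s)^H\ge1$, then
\begin{align}\label{variance}
\E_s\Big(\int_s^t\cos\phi_r~\txtd B_r^2\Big)^2\ge c(t-s)^{2H}.
\end{align}
\end{lemma}

\begin{proof}
By \textbf{(R1)} and \textbf{(R3)}, the integrals are $L^2$ limits of their piecewise linear approximations. As $B^1$ and $B^2$ are independent given $\cF_v$, we obtain~\eqref{mean}.

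For~\eqref{variance}, let $f=\cos\phi$ and $\cC=\int_s^tf~\txtd B^2$. Let $g$ be given by~\eqref{CM}, and put $\zeta=\int_s^tg~\txtd W^2$. Given $\cF_s$ and $W^1$, the mean of $\zeta B^2_{r,r'}$ is $\int_r^{r'}f$ for $[r,r']\subseteq[s,t]$. Passing to the limit in the approximations gives $\E_s[\zeta\cC]=\E_s\int_s^tf^2$. Moreover, $\E_s\zeta^2\lesssim(t-s)^{1-2H}\E_s\int_s^tf^2$. The Cauchy--Schwarz inequality thus yields
\[
\E_s\cC^2\ge c(t-s)^{2H-1}\int_s^t\E_sf_r^2~\txtd r.
\]
Finally, $\E_sf_r^2\ge\frac12\big(1-e^{-2\lambda^2\varsigma(r-s)^2}\big)\ge c$ on the right half of $[s,t]$.
\end{proof}

\begin{proposition}\label{prop:drift}
For large $\rho$ there is an event $\Omega_\rho$ with $\PP(\Omega_\rho)\ge1-C/\rho$ on which the following holds. If $0\le s\le t\le1$, $t<\tau$ and $\rho/2\le|Y|\le4\rho$ on $[s,t]$, then
\begin{align}\label{growth}
Y_t-Y_s\ge\rho^{1+\kappa}(t-s)-\rho/4.
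\end{align}
\end{proposition}

\begin{proof}
\textbf{Step one:} We discretize time. Define $h$ by $h^H=\rho^{\kappa-1}$. For $0\le i\le1/h$ let $t_i=ih$, and abbreviate $\E^i=\E_{t_i}$. Let $(\theta_i,\lambda_i)=(X_{t_i},Y_{t_i})$ if $t_i<\tau$ and $\rho/2\le|Y_{t_i}|\le4\rho$, and let $(\theta_i,\lambda_i)=(0,\rho)$ otherwise. We set $\phi^i_r=\theta_i+\lambda_iB^1_{t_i,r}$ and
\[
\cC_i+\txti\cS_i=\int_{t_i}^{t_{i+1}}e^{\txti\phi_r^i}~\txtd B_r^2,\qquad\tilde\cS_i=\int_{t_i}^{t_{i+1}}\sin\phi_r^{i-1}~\txtd B_r^2\quad(i\ge1).
\]
Let $w_i$ be the quantity $w$ of Lemma~\ref{lem:step} on $[t_i,t_{i+1}]$. Then $w_i$, $\cC_i$, $\cS_i$ and $\tilde\cS_i$ are $O_*(\rho^{4\kappa-1})$. By Lemma~\ref{lem:moments}, there is $c_1>0$ such that
\begin{align}\label{twomoments}
\E^i\cC_i^2\ge8c_1h^{2H},\qquad\E^{i-1}\tilde\cS_i=O_*\big(\exp(-c\rho^{2\kappa})\big).
\end{align}
We also introduce
\[
v_i=\int_{t_i}^{t_{i+1}}e^{-\rho^2\varsigma(r-t_i)^2/8}\Big(1+\rho|m_r^{t_i,1}-B^1_{t_i}|+4\rho^2\varsigma(r-t_i)^2\Big)|\dot m_r^{t_i,2}|~\txtd r.
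\]
By~\eqref{mdot} and the substitution $x=\rho(r-t_i)^H$, we have $v_i=O_*(\rho^{-1})$.

\textbf{Step two:} We estimate one increment. Suppose that $w_j\le c_0$ for all $j$, that $[s,t]$ is as in the statement, and that $[t_{i-1},t_{i+1}]\subseteq[s,t]$. Both $\E^i\cS_i$ and $\E^i\tilde\cS_i$ are given by the imaginary part of~\eqref{mean} with $v=t_i$. Their parameters are $(X_{t_i},Y_{t_i})$ and $(\phi^{i-1}_{t_i},Y_{t_{i-1}})$, respectively. The numbers $Y_{t_i}$ and $Y_{t_{i-1}}$ have the same sign. The mean value theorem and Lemma~\ref{lem:step} therefore give
\begin{align*}
|\E^i(\cS_i-\tilde\cS_i)|&\le v_i\big(|X_{t_i}-\phi_{t_i}^{i-1}|+\rho^{-1}|Y_{t_i}-Y_{t_{i-1}}|\big)\\
&\le v_i\big(|\cC_{i-1}|+Cw_{i-1}^2\big)\le\tfrac14\cC_{i-1}^2+v_i^2+Cv_iw_{i-1}^2,
\end{align*}
where we used $\rho^{-1}\le w_{i-1}$. Applying Lemma~\ref{lem:step} once more, we obtain
\begin{align}\label{increment}
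Y_{t_{i+1}}-Y_{t_i}\ge\tfrac14\E^i\cC_i^2+\tfrac14\big(\cC_i^2-\cC_{i-1}^2\big)+\mu_i-\epsilon_i,
\end{align}
with
\begin{align*}
\mu_i&=(\cS_i-\E^i\cS_i)+\tfrac14(\cC_i^2-\E^i\cC_i^2)+(\E^i\tilde\cS_i-\E^{i-1}\tilde\cS_i),\\
\epsilon_i&=v_i^2+Cv_iw_{i-1}^2+Cw_i^3+|\E^{i-1}\tilde\cS_i|.
\end{align*}

\textbf{Step three:} We sum the increments. The variables $\mu_i$ and $\epsilon_i$ are defined on the whole probability space. Since $12\kappa<1$, we have $\epsilon_i=O_*(\rho^{-2})$. Each of the three parts of $\mu_i$ forms a sequence of martingale differences. By Burkholder's inequality,
\[
\mu_*:=\max_k\Big|\sum_{1\le i\le k}\mu_i\Big|=O_*\big(h^{-1/2}\rho^{4\kappa-1}\big)=O_*\big(\rho^{1/(2H)+4\kappa-1}\big).
\]
Let $\Omega_\rho$ be the event that $\mu_*\le\rho/16$ and that $w_i\le c_0$ and $\epsilon_i\le c_1h^{2H}=c_1\rho^{2\kappa-2}$ for all $i$. By~\eqref{kappa}, each of these thresholds exceeds the corresponding $O_*$ bound by a positive power of $\rho$. There are polynomially many conditions, so Markov's inequality with a high moment gives $\PP(\Omega_\rho)\ge1-C/\rho$.

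On $\Omega_\rho$ we sum~\eqref{increment} over all $i$ with $[t_{i-1},t_{i+1}]\subseteq[s,t]$. The second terms telescope to $O(1)$. The rest of $[s,t]$ consists of at most three pieces of grid intervals, and by Lemma~\ref{lem:step} each of them changes $Y$ by $O(1)$. Using~\eqref{twomoments}, we arrive at
\[
Y_t-Y_s\ge c_1h^{2H-1}(t-s)-\rho/8-C.
\]
Since $h^{2H-1}=\rho^{(1-\kappa)(1/H-2)}$, the claim follows from~\eqref{kappa}.
\end{proof}

The drift points upwards for both signs of $Y$. This has two consequences.

\begin{corollary}\label{cor:large}
There is $C_0$ such that for large $\rho$
\[
\PP\big(Y_0\ge\rho,\ \tau>C_0\rho^{-\kappa}\big)+\PP\big(\tau>1,\ Y_1<-2\rho\big)\le C_0/\rho.
\]
\end{corollary}

\begin{proof}
Let $\rho_n=2^n\rho$. We work on $\bigcap_{n\ge0}\Omega_{\rho_n}$, whose complement has probability at most $C/\rho$. Suppose that $Y_s\in[\rho_n,2\rho_n)$ and $s+2\rho_n^{-\kappa}\le1$. By~\eqref{growth}, the process $Y$ stays above $3\rho_n/4$ until it reaches $2\rho_n$, and this takes time at most $2\rho_n^{-\kappa}$. Summing over $n$ gives the first bound.

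In the same way, if $Y_s\in[-2\rho_n,-\rho_n)$, then $Y$ reaches $-\rho_n$ within time $2\rho_n^{-\kappa}$. So for large $\rho$ it visits $[-\rho,\infty)$ before time $1$, whatever $Y_0$ is. By~\eqref{growth}, it cannot cross $[-2\rho,-\rho]$ downwards during $[0,1]$. This gives the second bound.
\end{proof}

\begin{theorem}\label{thm:explosion}
Let $H\in(1/4,1/3)$. For every initial point, the solution of~\eqref{example} explodes in finite time almost surely. Moreover, $\PP(\tau\le t)>0$ for every $t>0$.
\end{theorem}

\begin{proof}
\textbf{Step one:} Let $\epsilon,t\in(0,1]$ and $\rho'>0$. We claim that there is $C'$ with the following property. For every $\cF_0$-measurable initial point and every event $\cA\in\cF_0$ on which $|Y_0|\le\rho'$,
\begin{align}\label{claim}
\PP(\cA)\le2\epsilon+C'\,\PP\big(\cA\cap\{\tau\le t\}\big)^{1/2}.
\end{align}
Choose a large $\rho$ with $C_0/\rho\le\epsilon$ and $C_0\rho^{-\kappa}\le t/2$. Every point can be steered to $\{Y>\rho\}$ by a smooth control on $[0,1]$ which is constant near $1$. Indeed, we first follow the second vector field, if necessary, to make $Y\ne0$. We then follow the first one, forwards or backwards, until $X=\pi/2$. On this line the second vector field is $\partial_Y$.

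The strip $\{|Y|\le\rho'\}$ is compact modulo $2\pi$ in $X$. By continuity, we find $\vartheta>0$ and finitely many such controls with the following property. To each point of the strip we can measurably assign one of them, say $\psi$, such that the solution driven by $T_\psi\mathbf x$ exists on $[0,1]$ and ends in $\{Y>\rho\}$ whenever $\|\mathbf x\|_{p;[0,1]}\le\vartheta$.

Choose $t_0\le t/2$ with $\PP(\|\BB\|_{p;[0,t_0]}>\vartheta)\le\epsilon$. On $\cA$, let $\psi$ be the control assigned to the initial point, extended by a constant, and set $\tilde\psi=\psi(\cdot/t_0)$. Outside $\cA$ let $\tilde\psi=0$. Let $\tilde\tau$ be the explosion time for the driver $T_{\tilde\psi}\BB$. After time $t_0$, this driver has the same increments as $\BB$. Corollary~\ref{cor:large}, applied from time $t_0$, gives
\[
\PP\big(\cA\cap\{\tilde\tau\le t\}\big)\ge\PP(\cA)-2\epsilon.
\]
By~\eqref{CM} and \textbf{(R1)}, the driver $T_{\tilde\psi}\BB$ on $[0,1]$ results from replacing $\txtd W$ with $\txtd W+g~\txtd v$. Here $g\in L^2(0,1)$ is $\cF_0$-measurable and takes values in a fixed finite set. The Cameron--Martin formula and the Cauchy--Schwarz inequality now prove~\eqref{claim}. Taking $\cA$ to be the whole space and $\epsilon=1/4$ gives $\PP(\tau\le t)>0$.

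\textbf{Step two:} Suppose that $P_\infty:=\PP(\tau=\infty)>0$. By stationarity of the increments, Corollary~\ref{cor:large} and~\eqref{claim} can be applied from any integer time, with the same constants. Applying the corollary from the times $n-1$ and $n$, we find $\rho'$ such that
\[
\cA_n=\{\tau>n,\ |Y_n|\le\rho'\}
\]
has probability at least $P_\infty/2$ for all $n\ge1$. Then~\eqref{claim} with $t=1$ and $\epsilon=P_\infty/8$ yields $\PP(n<\tau\le n+1)\ge(P_\infty/(4C'))^2$ for all $n\ge1$. This is impossible, since these events are disjoint.
\end{proof}

Corollary~\ref{cor:rde}, Theorem~\ref{thm:critical} and Theorem~\ref{thm:explosion} combine to the following dichotomy.

\begin{corollary}
For $H\in(1/4,1/2)$ the following statements are equivalent.
\begin{enumerate}
\item For all $n$ and $d$, every smooth $G:\R^n\to L(\R^d,\R^n)$ with bounded derivatives of every positive order, and every $y_0\in\R^n$, the solution of $\txtd y=G(y)~\txtd\BB$ is almost surely global.
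\item $H\ge1/3$.
\end{enumerate}
\end{corollary}

We finally show that probability cannot be avoided in Theorem~\ref{thm:ibound}. Non-explosion for geometric drivers under a linear growth condition is asserted in the preprint~\cite{GL09}. The next example shows that boundedness of the derivatives alone is not sufficient for this.

\begin{proposition}\label{prop:det}
For every $\gamma\in(1/3,1/2)$ there is a weakly geometric $\gamma$-H\"older rough path $\mathbf x$ on a compact interval such that~\eqref{example}, driven by $\mathbf x$ and started at $(\pi/2,1)$, explodes.
\end{proposition}

\begin{proof}
The second vector field equals $\partial_Y$ on $\{X=\pi/2\}$ and $-\partial_Y$ on $\{X=3\pi/2\}$. Starting from $(\pi/2,\lambda)$ with $\lambda\ge1$, we let the driver run through six straight segments with increments
\[
\Big(0,\frac1\lambda\Big),\quad\Big(\frac\pi{\lambda+1/\lambda},0\Big),\quad\Big(0,-\frac2\lambda\Big),\quad\Big(\frac\pi{\lambda+3/\lambda},0\Big),\quad\Big(0,\frac1\lambda\Big),\quad\Big(-\frac{2\pi}{\lambda+4/\lambda},0\Big).
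\]
This cycle takes the solution to $(\pi/2,\lambda+4/\lambda)$. It has length $O(\lambda^{-1})$ and total increment $O(\lambda^{-3})$. If it starts at the origin, then
\[
\int x^1~\txtd x^2=\frac\pi\lambda\Big(\frac1{\lambda+3/\lambda}-\frac1{\lambda+1/\lambda}\Big)=O(\lambda^{-4}).
\]
We concatenate these cycles with $\lambda_1=1$ and $\lambda_{n+1}=\lambda_n+4/\lambda_n$, so that $\lambda_n$ is of order $\sqrt n$. The $n$-th cycle is run at constant speed in time $T_n=n^{-1/(2\gamma)}$. These times are summable because $\gamma<1/2$.

The length of the $n$-th cycle is $O(T_n^\gamma)$. Hence the canonical lift is $\gamma$-H\"older on each cycle, uniformly in $n$. Over a whole cycle, both levels of the lift are $O(n^{-3/2})$, which is $O(T_n)$ because $\gamma>1/3$. By Chen's relation, the lift is $\gamma$-H\"older on $[0,\sum_nT_n)$, and it extends to the closed interval. On the other hand, $Y$ passes through the values $\lambda_n\to\infty$.
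\end{proof}

\end{document}
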